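\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\E}{\mathbf E}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\cost}{cost}
\newcommand{\Greedy}{\mathsf{Greedy}}
\newcommand{\Status}{\mathsf{Status}}
\newcommand{\Hist}{\mathsf{History}}
\newcommand{\Sparse}{\mathsf{Sparse}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\avg}[1]{\langle #1\rangle}

\title{A $(2/3-\eps)$-Approximation of Maximum Matching in $n^{1.5}$ Time,\\ and the Limit of Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

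\begin{document}
\maketitle

\begin{abstract}
We give a sublinear-time algorithm that estimates the maximum matching size of a general graph within a factor $2/3-\eps$ in $O(n^{1.5-\eps/2})$ time. The best previous ratio in $\tO(n^{1.5})$ time was $0.5109$. The same method achieves ratio $1/2+\eps$ in $n^{1+O(\eps)}$ time, and ratio $1-\eps$ in truly subquadratic time. With adjacency list access, all these guarantees are purely multiplicative.

We also prove that ratio $1/2+\eps$ requires $n^{1+\Omega(\eps^3)}$ queries. Thus $1/2$ is the exact approximation threshold for $n^{1+o(1)}$ time.
\end{abstract}

\section{Introduction}

Let $\mu(G)$ denote the size of a maximum matching in an $n$-vertex graph $G=(V,E)$. We ask how accurately $\mu(G)$ can be estimated in time far below $n^2$. An \emph{$(\alpha,\gamma)$-approximation} is a number between $\alpha\mu(G)-\gamma$ and $\mu(G)$. It is \emph{multiplicative} if $\gamma=0$. The graph is accessed in one of two standard ways.
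\begin{itemize}
\item \textbf{Adjacency list.} A query $(v,i)$ returns the $i$-th neighbor of $v$, if there is one.
\item \textbf{Adjacency matrix.} A query $(u,v)$ tells whether $uv\in E$. Additive error is unavoidable here, since finding a lone edge takes $\Omega(n^2)$ queries.
\end{itemize}

The first algorithms were designed for graphs of small degree \cite{PR07,NO08,YYI09}. Without a degree bound, the known results fall into three groups.
\begin{itemize}
\item \emph{Close to linear time.} Behnezhad \cite{Beh21} obtains ratio $1/2-\eps$ in $\tO(n)$ time. Behnezhad, Roghani, Rubinstein and Saberi \cite{BRRS23} obtain $1/2+2^{-O(1/\rho)}$ in $O(n^{1+\rho})$ time.
\item \emph{Time $\tO(n^{1.5})$.} Mahabadi, Roghani and Tarnawski \cite{MRT25}, the work closest to ours, obtain $0.5109$.
\item \emph{Close to quadratic time.} Ratio $2/3-\eps$ is possible in $n^{2-\Omega_\eps(1)}$ time \cite{BRR23a,BKS23a}, and slightly more than $2/3$ is possible on bipartite graphs \cite{BRR23a}. With matrix access, a $(1,\eps n)$-approximation takes $n^{2-\Omega_\eps(1)}$ time \cite{BKS23b}.
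\end{itemize}

\paragraph{Our results.} We raise the ratio in both main theorems of \cite{MRT25} to $2/3-\eps$, with a slightly smaller running time. All our algorithms work for general graphs and succeed with high probability.

\begin{theorem}\label{thm:list}
For every fixed $\eps\in(0,1/6)$, a multiplicative $(2/3-\eps)$-approximation of $\mu(G)$ can be computed in $O(n^{1.5-\eps/2})$ time from the adjacency list.
\end{theorem}

\begin{theorem}\label{thm:matrix}
For every fixed $\eps\in(0,1/6)$, a $(2/3-\eps,o(n))$-approximation of $\mu(G)$ can be computed in $O(n^{1.5-\eps/2})$ time from the adjacency matrix.
\end{theorem}

The method applies across the whole range of running times.

\begin{theorem}\label{thm:range}
The following ratios are achievable, multiplicatively from the adjacency list and with additive error $o(n)$ from the adjacency matrix:
\begin{enumerate}[label=(\roman*)]
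\item $1/2+\rho/10^4$ in $\tO(n^{1+\rho})$ time, for every fixed rational $\rho\in(0,1/2]$;
\item $1-1/m-\eps$ in $\tO(n^{2-2^{1-m}})$ time, for every fixed integer $m\ge2$ and fixed $\eps>0$.
\end{enumerate}
\end{theorem}

Part (i) improves the advantage over $1/2$ in \cite{BRRS23} from $2^{-O(1/\rho)}$ to $\Omega(\rho)$. To our knowledge, part (ii) is the first truly subquadratic approximation scheme in the list model.

Beating $2/3$ by a constant takes $n^{1.2-o(1)}$ list queries \cite{BRR23a}. The natural next goal would therefore be ratio $2/3-\eps$ in near-linear time. We show that this is impossible, as is every constant ratio above $1/2$.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that, for every fixed $\eps\in(0,1/2)$, computing a $(1/2+\eps,o(n))$-approximation of $\mu(G)$ with probability $2/3$ requires $\Omega(n^{1+c\eps^3})$ queries. This holds even if list and matrix queries are both allowed.
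\end{theorem}

Hence the ratio of \cite{Beh21} is optimal for $n^{1+o(1)}$ time, and ratio $1/2+\eps$ has complexity $n^{1+\eps^{\Theta(1)}}$ as $\eps\to0$. We do not determine the exact power of $\eps$, nor whether the exponent $1.5$ is needed to approach $2/3$.

\paragraph{Related work.} Every constant ratio needs $\Omega(n)$ queries \cite{PR07}. Ratios tending to $1$ need almost quadratically many queries in both models \cite{BRR24,ABRR25}. For maximum degree $\Delta$, additive error $\eps n$ needs $\Delta^{\Omega(1/\eps)}$ queries \cite{BRR23b}. Cohen and Roghani \cite{CR26} match this on bipartite graphs. They too simulate a first-order optimization method locally, by different means. Assadi, Jiang and Xiang \cite{AJX26} recently proved that $1/2$ is the threshold for single-pass semi-streaming matching.

\paragraph{Paper organization.} Section~\ref{sec:overview} explains the ideas and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:alg} gives the algorithm in terms of a numerical \emph{selling rule}, and Section~\ref{sec:rules} constructs three such rules. Sections~\ref{sec:mult} and~\ref{sec:matrix} derive the upper bounds in the two models. Section~\ref{sec:lower} proves the lower bound.

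\section{Technical Overview}\label{sec:overview}

The algorithm of \cite{MRT25} augments a maximal matching. We work with the dual problem instead. For a large constant number $N$ of rounds, each vertex holds a price $y_j(v)\in[0,1]$. An edge is \emph{violated} if its two prices sum to noticeably less than $1$. In each round we run random greedy independent set on a sample of the violated edges, and raise the prices of the vertices it kills. The prices are defined implicitly and evaluated by nested oracles.

\paragraph{Challenge (1): nested oracles multiply their costs.} Each round is allowed to increase the cost of an oracle call by a factor $q=n^{1/N}$. In return, the violated edges that survive the round become $q$ times sparser. We record this progress in a \emph{level} for each edge. A candidate edge is tested against the rounds in order, so only a few candidates reach the expensive tests.

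\paragraph{Challenge (2): dense parts of the graph keep returning.} An edge that is covered now may be violated later, so one initial sparsification is not enough. In every round we therefore evaluate the prices of at most about $\sqrt n$ random vertices and scan their neighborhoods. This yields an explicit filter that reduces the relevant degrees to about $\sqrt n$ during the first half of the rounds. The idea is that of the containers of Kleitman and Winston \cite{KW82}. After surviving another $N/2$ rounds as a violated edge, an edge lies in a graph of polylogarithmic degree. There we can compute near-optimal matchings directly, which also takes care of odd cycles.

\paragraph{Challenge (3): an edge is covered only half of the time.} Doubling the average prices would give ratio $1/2$. To do better, think of each vertex as selling an asset at its current price, as in one-way trading \cite{EFKT01}. Sales lower the price, and its revenue is its value in the final cover. We give a selling rule under which the two ends of each edge earn at least $1$ together. The regret bound of online gradient descent \cite{Zin03} then limits the total to $\frac32\mu(G)$. The ratio $2/3$ is familiar from matching problems with two batches of edges \cite{GKK12,LS17}. Here the good half of the rounds can be different for every edge.

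\paragraph{The lower bound.} Each vertex is labeled with a random walk whose later steps are increasingly expensive to learn. In one distribution almost all edges join walks with mirror-image futures, which gives a fractional vertex cover of size about $n/4$. In the other, a few edges ignore this constraint and form an almost perfect matching. Hiding sparse edges among denser ones, and adding noise to stop long-range inference, follow \cite{BRR23a,BRR23b,ABRR25}. To our knowledge, the use of gambler's-ruin walks to approach the ratio $1/2$ originates in the streaming lower bound \cite{AJX26}.

\section{Preliminaries}\label{sec:prelim}

Write $\mu=\mu(G)$, $[N]=\{1,\dots,N\}$, $a^+=\max(a,0)$ and $\clip(a)=\min(1,a^+)$. We assume $n$ is large. The notation $\tO$ hides powers of $\log n$, whose exponents may depend on the fixed parameters. We use two known results.

\begin{proposition}[\cite{Beh21}]\label{prop:beh}
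From the adjacency list, one can compute in $\tO(n)$ time a number that lies in $[\mu/3,\mu]$ with high probability.
\end{proposition}

\begin{proposition}[Tutte--Berge formula]\label{prop:tb}
There is a set $U\subseteq V$ with $\mu=|U|+\sum_K\lfloor |K|/2\rfloor$, where $K$ ranges over the components of $G-U$.
\end{proposition}

The process $\Greedy(\Gamma,t)$ on a graph $\Gamma$ is defined as follows. Every vertex has an independent clock that rings once, at an exponential time of rate $1$. All vertices start \emph{undecided}. When an undecided vertex rings before time $t$, it becomes a \emph{pivot} and its undecided neighbors are \emph{killed}. The next lemma is the symmetry behind Veldt's vertex cover algorithm \cite{Vel24}; see also \cite{ABKNS25}.

\begin{lemma}\label{lem:load}
Let $\Gamma$ contain each edge $e$ of a fixed graph independently with probability $p_e$. There are numbers $a_e\in[0,t]$ such that $\Greedy(\Gamma,t)$ kills each vertex $v$ with probability $\sum_{e\ni v}a_e$.
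\end{lemma}
\begin{proof}
Reveal whether $e\in\Gamma$ only when an endpoint becomes a pivot. While both endpoints are undecided, each kills the other at rate $p_e$. Let $a_e$ be $p_e$ times the expected length of this period, up to time $t$.
\end{proof}

The outcome at $v$ is computed by the usual recursion $\Status(v)$. It takes a list containing all $\Gamma$-neighbors of $v$, and possibly other vertices. It goes through those that ring before both $v$ and time $t$, in order of ringing. It \emph{probes} each such $w$: it checks whether $vw\in\Gamma$ and, if so, calls $\Status(w)$. It answers ``killed'' at the first pivot found. If there is none, $v$ is a pivot or undecided according to its own clock. We count calls without caching.

We need a weighted form of the bound of \cite{YYI09} that also covers non-edges (compare \cite{MRTV26}). The proof adapts the potential argument of \cite{DMM26}.

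\begin{lemma}\label{lem:probe}
Fix $\Gamma$, a time $t\le\infty$, distinct vertices $v,w$, and a nonincreasing function $\varphi\ge0$. Let $t(u)$ be the time at which $u$ is decided, or $t$ if it stays undecided. Let $Q(u)$ be the number of times $v$ probes $w$ during $\Status(u)$. Then
\[
\E\sum_u\varphi(t(u))\,Q(u)\le\int_0^t\varphi(s)e^{-s}\,ds .
\]
\end{lemma}
\begin{proof}
Consider sequences $(u_0,\dots,u_L)$ with $u_0=w$, $u_1=v$ and $u_iu_{i+1}\in\Gamma$ for $i\ge1$. Call one a \emph{chain} if, for every $i<L$, the vertex $u_{i+1}$ is undecided just before $u_i$ rings. It is \emph{completed} when $u_{L-1}$ rings. A probe counted by $Q(u)$, with its call stack, is a chain that ends at $u$ and is completed by time $t(u)$. Different probes give different chains.

A sequence is \emph{pending} if $u_0,\dots,u_{L-2}$ have rung with the chain conditions satisfied, $u_{L-1}$ has not rung, and $u_L$ is undecided. Initially only $(w,v)$ is pending. Take a pending sequence, and let $d$ count the undecided neighbors of $u_L$ other than $u_{L-1}$. At rate $1$ the sequence is completed and replaced by at most $d$ pending extensions. At rate $d$ one of those neighbors kills $u_L$, and the sequence stops being pending. Pending sequences arise in no other way.

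So each pending sequence contributes at most $(d-1)-d=-1$ to the drift of their number. At time $s$ their expected number is therefore at most $e^{-s}$. Each is completed at rate $1$, and the lemma follows.
\end{proof}

\section{Algorithm for General Graphs}\label{sec:alg}

In this section we assume \emph{slot access}. We are given a positive integer $\Delta$ with $\mu\le\Delta=O(n)$. Every vertex has $\Delta$ slots, each readable in constant time. Each of its neighbors occupies exactly one slot, and the other slots are empty.

\subsection{A Multi-Round Algorithm}

Fix a rational $\delta\in(0,1)$ and an integer $N$ such that $k=\delta N$ is an integer. Call $X\subseteq[N]$ \emph{admissible} if, for some $i\ge0$, we have $X\subseteq\{i+1,\dots,N\}$ and $|X|\le\max(i,k)$. These will be the sets of rounds in which an edge can go unattended.

\begin{definition}
A \emph{selling rule} with constants $C,H\ge1$ assigns to each $y\in[0,1]^N$ a value $z(y)\in[0,H]$ and rates $h_1,\dots,h_N\in[0,H]$, where $h_j$ depends only on $y_1,\dots,y_j$. It also has fixed weights $\kappa_j\in[0,H]$, with $\kappa_j=0$ for $j\le k$ and $\frac1N\sum_j\kappa_j\le C$. We require:
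\begin{enumerate}[label=(R\arabic*)]
\item For all $y$ and all $x\in[0,1]$, \ $z(y)\le Cx+\frac1N\sum_jh_j(y_j-x)$.
\item For all $y,y'$, all $t\in\{k,\dots,N\}$ and all admissible $X\subseteq[t]$, with $d_j=(1-y_j-y'_j)^+$,
\[
z(y)+z(y')+\frac HN\sum_{j\in[t]\setminus X}d_j+\frac1N\sum_{j>t}\kappa_jd_j\ge1 .
\]
\end{enumerate}
The pair $(\delta,C)$ is \emph{achievable} if, for some $H$, such rules exist for arbitrarily large $N$.
\end{definition}

Fix an achievable pair and a small $\eps>0$. Put $\Lambda=4/\eps^2$ and $\eta=N^{-1/2}$, where the constant $N$ is so large that $\eta(\Lambda+2H)^2\le\eps$. Let
\[
q=\Delta^{1/N},\qquad \beta=1/\ln n,\qquad L_j=\max(j,k).
\]

\begin{algo}\label{alg:main}
Start with prices $y_1(v)=0$ and levels $\ell_1(e)=\infty$. In round $j=1,\dots,N$, the \emph{deficit} of an edge is $d_j(uv)=(1-y_j(u)-y_j(v))^+$. The edge is \emph{violated} if its deficit exceeds $\eps$. Perform the following steps, with independent randomness.
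\begin{enumerate}
\item \textbf{Dense step.} Run $\Greedy$ on all violated edges until time $\beta q^{-L_j}$.
\item \textbf{Sparse step.} Put each violated edge with $1\le\ell_j(e)<\infty$ into $\Gamma_j$ with probability $q^{1-\ell_j(e)}$. Run $\Greedy(\Gamma_j,\beta)$.
\item \textbf{Matching step.} Let $R_j$ consist of the edges of level $0$ and positive deficit. Find a matching $M_j\subseteq R_j$ whose total deficit $d_j(M_j)$ is at least $1-\eps$ times the maximum.
\item \textbf{Levels.} An edge is \emph{exposed} if it is violated and both endpoints stay undecided in both steps 1 and 2. An exposed edge gets level $L_j$ if $\ell_j(e)=\infty$, and level $(\ell_j(e)-1)^+$ otherwise. Other edges keep their level. This defines $\ell_{j+1}$.
\item \textbf{Prices.} Let $g_j(v)\in\{0,1,2\}$ count the steps among 1 and 2 that killed $v$. Let $h_j(v)$ be the rule's rate for $y_1(v),\dots,y_j(v)$. Set
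\[
p_j(v)=\Lambda g_j(v)+\kappa_j\mathbf 1[v\in V(M_j)],\qquad
y_{j+1}(v)=\min\bigl\{1,\ (y_j(v)-\eta h_j(v))^++\eta p_j(v)\bigr\}.
\]
\end{enumerate}
With $z(v)=z(y_1(v),\dots,y_N(v))$, the result is
$Z=\sum_vz(v)+\frac1N\sum_j\kappa_jd_j(M_j)$.
\end{algo}

A vertex has at most $6^N$ possible price histories. Hence prices, rates and deficits range over a fixed finite set, and all calculations with them can be tabulated. Note also that a finite level satisfies $k+2-j\le\ell_j(e)\le N$. In particular, $R_j$ is empty for $j\le k+1$.

\subsection{Sublinear Time Implementation of Algorithm~\ref{alg:main}}

The procedure $\Hist_j(v)$ returns $y_1(v),\dots,y_j(v)$ and the outcomes at $v$ of all rounds before $j$. The procedure $\Hist_{j+1}(v)$ calls $\Hist_j(v)$ and then evaluates the three steps of round $j$ at $v$, as follows.

\paragraph{Dense steps.} These are executed in advance, in the order $j=1,\dots,N$. We store the pivots and the array
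\[
b_j(w)=\min\{y_j(u): u\text{ is a pivot of this step and }uw\in E\},\qquad \min\emptyset=\infty .
\]
A vertex $w$ is killed exactly when $y_j(w)+b_j(w)<1-\eps$. To execute the step, draw all clocks and take the vertices that ring in time, in order. For each, call $\Hist_j$ and use the current array to see whether it is a pivot. If so, scan its slots and update the array.

If $vw$ is exposed in round $j$, then $y_j(v)+y_j(w)<1-\eps\le y_j(w)+b_j(w)$. Thus
\begin{equation}\label{eq:filter}
y_j(v)<b_j(w).
\end{equation}
This condition can be checked without knowing the price of $w$.

\paragraph{Testing a level.} Given an edge $vw$ and the output of $\Hist_j(v)$, the next procedure decides whether $\ell_j(vw)=\ell$, for a finite $\ell\ge0$.

\begin{algo}[$\Test_j(v,w,\ell)$]
For $i=1,\dots,j-1$, with $\lambda=\ell_i(vw)$ already known:
\begin{enumerate}
\item If the level that $vw$ would get by being exposed in round $i$ exceeds $\ell+j-1-i$, reject.
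\item If $v$ was decided in the dense or sparse step of round $i$, the edge was not exposed. The same holds if $\lambda=\infty$ and $y_i(v)\ge b_i(w)$. In these cases go to the next $i$.
\item Call $\Hist_i(w)$. If $vw$ was violated in round $i$, also call $\Sparse_i(w)$, defined below. This determines $\ell_{i+1}(vw)$.
\end{enumerate}
If $\ell_j(vw)=\ell$, call $\Hist_j(w)$ and return $d_j(vw)$. Otherwise reject.
\end{algo}

Step 1 is correct because finite levels drop by at most one per round and $L_i$ is nondecreasing. Step 2 is correct by \eqref{eq:filter}.

\paragraph{Sparse steps.} For $\max(1,k+2-j)\le\ell\le N$, let $S_{j,\ell}$ contain each edge of $G$ independently with probability $q^{1-\ell}$. Then $\Gamma_j$ consists of the violated edges $e$ with $e\in S_{j,\ell_j(e)}$. The procedure $\Sparse_j(v)$ is $\Status(v)$ for this graph. It calls $\Hist_j(v)$ and lists the edges at $v$ in all sets $S_{j,\ell}$. It probes $w$ by running $\Test_j(v,w,\ell)$ for each $\ell$ with $vw\in S_{j,\ell}$.

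The sets $S_{j,\ell}$ are generated lazily, as in \cite{Beh21}. On the first request at $v$, sample its slots by geometric skipping. Discard sampled edges whose other endpoint was requested earlier, since these were decided then. Record the remaining edges at both endpoints. By a Chernoff bound, with high probability every listing in round $j$ takes time
\begin{equation}\label{eq:raw}
\tO(\Delta q^{j-1-k})=\tO(\Delta^{1-\delta}q^{j-1}).
\end{equation}
In the analysis we charge this fixed amount for each listing.

\paragraph{Matching steps.} For $j>k+1$, we read the list of $v$ in $R_j$ by calling $\Hist_j(v)$ and running $\Test_j(v,w,0)$ on all neighbors $w$. We then use standard local improvement \cite{NO08,YYI09}, in the following form.

\begin{lemma}\label{lem:match}
The matching $M_j$ has a local oracle with the following property. Suppose $R_j$ has maximum degree $\tO(1)$ and the oracle is called once at every vertex. Then in expectation each list of $R_j$ is read $\tO(1)$ times, and the other work is $\tO(n)$.
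\end{lemma}
\begin{proof}
Use deficits as weights, and start with $M=\emptyset$. A \emph{move} is a connected set of at most $s=O(1/\eps)$ vertices. Applying it removes the edges of $M$ that touch it and inserts a heaviest matching inside it. Its \emph{gain} is the resulting change of weight.

A phase goes through the constantly many positive gain values in decreasing order. For each value, it takes the moves of that gain that are disjoint from those already chosen, and chooses a maximal disjoint family of them. It does so by running $\Greedy(\cdot,\infty)$ on their intersection graph. Finally it applies all chosen moves, gaining at least the sum of their gains.

Let $M^\circ$ be a heaviest matching, of weight $W$. Along each path or cycle of $M\cup M^\circ$, split the $M^\circ$-edges into consecutive groups of $\lceil2/\eps\rceil$, and delete the lightest edge of each full group. The remaining components are disjoint moves with total gain at least $(1-\eps/2)W-d_j(M)$. Each one with positive gain meets a chosen move of at least the same gain, and a chosen move meets at most $s$ of them. So a phase closes a $1/s$ fraction of this gap, and $O(s\log(1/\eps))$ phases give weight $(1-\eps)W$.

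There are constantly many runs of $\Greedy$, and we evaluate each by $\Status$. Suppose every move is queried once in some run. Conditioned on the earlier runs, Lemma~\ref{lem:probe} with $\varphi=1$ shows that each move is visited $\tO(1)$ times in expectation. A visit needs only lists and outcomes of earlier runs within constant distance. So does finding the final partner of a vertex. A ball of constant radius contains $\tO(1)$ vertices and moves, so induction over the runs proves the lemma.
\end{proof}

\subsection{Analysis of the Approximation Ratio}

In this subsection, $O(\cdot)$ hides only constants depending on $C$ and $H$. We first prove the regret bound of \cite{Zin03} with an error term that vanishes at inactive vertices.

\begin{claim}\label{clm:regret}
For every vertex, omitted from the notation, and every $x\in[0,1]$,
\[
\sum_j(h_j-p_j)(y_j-x)\le\frac{x^2}{2\eta}+\eta(\Lambda+2H)\sum_jp_j .
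\]
\end{claim}
\begin{proof}
Let $\bar h_j=\min(h_j,y_j/\eta)$, so that $y_{j+1}=\min\{1,y_j+\eta(p_j-\bar h_j)\}$. Prices start at $0$ and stay nonnegative, so $\sum\bar h_j\le\sum p_j$. Moreover,
\[
(y_{j+1}-x)^2\le(y_j-x)^2-2\eta(\bar h_j-p_j)(y_j-x)+\eta^2(p_j^2+\bar h_j^2).
\]
Sum over $j$ and use $p_j\le2\Lambda+H$ and $\bar h_j\le H$. This gives
$\sum(\bar h_j-p_j)(y_j-x)\le x^2/(2\eta)+\eta(\Lambda+H)\sum p_j$.
Finally, $h_j\ne\bar h_j$ implies $y_j=\eta\bar h_j$. Hence $(h_j-\bar h_j)(y_j-x)\le H\eta\bar h_j$ for every $j$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $\bar g=\frac1N\sum_{j,v}g_j(v)$. Then $\E Z+\E\bar g/\eps\le(C+O(\eps))\mu$.
\end{lemma}
\begin{proof}
Take $U$ from Proposition~\ref{prop:tb}. Call a component of $G-U$ \emph{small} if it has at most $1+1/\eps$ vertices. Let $x$ equal $1$ on $U$, $0$ on small components, and $1/2$ elsewhere. Let $E_0$ be the set of edges inside small components, and let $\nu=\sum_{K\text{ small}}\lfloor|K|/2\rfloor$. Then
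\[
\|x\|_1+\nu\le(1+\eps)\mu,\qquad |E_0|\le2\mu/\eps,\qquad x(u)+x(v)\ge1\ \text{ for } uv\in E\setminus E_0 .
\]
A matching contains at most $\nu$ edges of $E_0$. Since the edges of $M_j$ have positive deficit,
$d_j(M_j)\le\nu+\sum_{v\in V(M_j)}(x(v)-y_j(v))$. Together with (R1), this gives
\begin{equation}\label{eq:Z}
Z\le C(\|x\|_1+\nu)+\frac1N\sum_j(h_j-p_j)\cdot(y_j-x)-\frac\Lambda N\sum_jg_j\cdot(x-y_j),
\end{equation}
where the dot products are over vertices. By Claim~\ref{clm:regret}, the middle term is at most
\[
\eta\|x\|_1/2+\eta(\Lambda+2H)(\Lambda\bar g+2H\mu)\le\eps\bar g+2\eps\mu .
\]

For the last term, condition on the rounds before $j$. Apply Lemma~\ref{lem:load} to the dense and sparse steps. It gives weights $a_e\in[0,2\beta]$ on the violated edges with $\E g_j(v)=\sum_{e\ni v}a_e$. For a violated edge $e$, the sum of $x-y_j$ over its endpoints is at least $\eps-\mathbf1[e\in E_0]$. Therefore
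\[
\E[g_j\cdot(x-y_j)]\ge\eps\sum_ea_e-2\beta|E_0|\ge\frac\eps2\E\sum_vg_j(v)-\frac{4\beta\mu}\eps .
\]
Substitute this in \eqref{eq:Z}, and use $\Lambda\eps/2=2/\eps$ and $\beta=o(1)$.
\end{proof}

\begin{lemma}\label{lem:lowerZ}
$\E\min(Z,\mu)\ge(1-O(\eps))\mu$.
\end{lemma}
\begin{proof}
Fix a maximum matching $M^*$ and an edge $e=uv\in M^*$. Let $t\in\{k+1,\dots,N\}$ be the last round in which $e$ has positive level. Let $i$ be the round of its first exposure, and let $X$ be the set of rounds in $\{i+1,\dots,t\}$ in which it is exposed. If $e$ is never exposed, let $X=\emptyset$. Every round in $X$ lowers the level, so $|X|\le L_i$ and $X$ is admissible.

In a round $j\in[t]\setminus X$ other than $i$, the edge is not exposed. Hence
\[
d_j(e)\le\eps+g_j(u)+g_j(v)+\mathbf1[u\text{ or }v\text{ is a pivot in step 1 or 2 of round }j].
\]
The indicator has expectation at most $4\beta$. In a round $j>t$, either $e\in R_j$ or $d_j(e)=0$. Also $d_j(M_j)\ge(1-\eps)d_j(M^*\cap R_j)$. Summing (R2) over $M^*$ therefore gives $Z\ge(1-\eps)\mu-Y$, for a random variable $Y\ge0$ with
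\[
\E Y\le H\bigl((1/N+\eps+4\beta)\mu+\E\bar g\bigr).
\]
Since $Z\ge0$, Lemma~\ref{lem:upper} gives $\E\bar g=O(\eps\mu)$. Thus $\E Y=O(\eps\mu)$.
\end{proof}

\subsection{Running Time Analysis}

Let $t_j(v)$ be the time at which $v$ is decided in the sparse step of round $j$, or $\beta$ if it stays undecided. Put
\[
\omega_j(v)=\min\{q,\ \beta/t_j(v)\}\in[1,q].
\]
A vertex that is decided early may be asked about often, but it is cheap to evaluate. The weights $\omega_j$ account for this. A similar balance is used for a single implicit residual graph in \cite{MT26}.

\begin{lemma}\label{lem:degree}
With high probability, the following hold for all rounds $j$, vertices $w$ and finite levels $\ell$.
\begin{enumerate}[label=(\alph*)]
\item Only $\tO(q^{L_j})$ neighbors $v$ of $w$ stay undecided in the dense step and have $y_j(v)<b_j(w)$.
\item For $\ell\ge1$, only $\tO(q^{\ell-1}\omega_j(w))$ violated edges of level $\ell$ join $w$ to vertices that stay undecided in the sparse step.
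\item Only $\tO(q^\ell)$ edges at $w$ have level at most $\ell$, at any point of the algorithm.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on the earlier rounds, and let $c$ be a large constant.

For (a), fix a threshold $\theta$. Suppose $w$ ends the step with at least $cq^{L_j}\ln n/\beta$ undecided neighbors of price below $\theta$. Then such neighbors became pivots at no less than this rate throughout the step. The probability that this happens and none becomes a pivot is at most $n^{-c}$. Take a union bound over $w$ and the possible values $\theta$ of $b_j(w)$.

For (b), fix a time $s=\beta2^{-a}\ge\beta/(2q)$, with $a\ge0$ an integer. Reveal $\Gamma_j$ as in Lemma~\ref{lem:load}. While $w$ is undecided, each violated level-$\ell$ edge to an undecided vertex kills it at rate $q^{1-\ell}$. So, except with probability $n^{-c}$, if $w$ is undecided at time $s$ then it has at most $cq^{\ell-1}\ln n/s$ such edges left. A union bound proves (b) whenever $t_j(w)\ge\beta/q$, by choosing $s\in[t_j(w)/2,t_j(w))$.

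For (c), each edge at $w$ received its current level $\ell'\le\ell$ by being exposed in some round $i$. If it came from level $\infty$, then $L_i=\ell'$, and the edge is counted in (a) by \eqref{eq:filter}. If it came from level $\ell'+1$, it is counted in (b) with $t_i(w)=\beta$. There are constantly many choices of $i$ and $\ell'$.

Finally, if $t_j(w)<\beta/q$ then $\omega_j(w)=q$, and (b) follows from (c).
\end{proof}

Let $\mathcal G_j$ be the event that these bounds hold through the end of round $j$. Define
\[
A_j=\E\Bigl[\mathbf1_{\mathcal G_{j-1}}\sum_v\cost(\Hist_j(v))\Bigr],\qquad
B_j=\E\Bigl[\mathbf1_{\mathcal G_j}\sum_v\omega_j(v)\cost(\Sparse_j(v))\Bigr].
\]
The costs include all recursive calls, but not the advance execution of the dense steps. The first cost is determined by the rounds before $j$, and the second by the rounds up to $j$.

\begin{lemma}\label{lem:time}
Let $W=n\Delta^{1-\delta}$. Then $A_j=\tO(Wq^{j-1})$ and $B_j=\tO(Wq^j)$. The dense steps take expected time $\tO(W)$, counting only outcomes in $\mathcal G_N$.
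\end{lemma}
\begin{proof}
Condition on an outcome in $\mathcal G_{j-1}$ of the rounds before $j$.

\emph{Calls made by tests.} Fix $w$, $\ell$ and $i<j$, and let $a=\ell+j-1-i$. Suppose $\Test_j(v,w,\ell)$ reaches step 3 for this $i$. Then either $\ell_i(vw)\le a+1$, or else $L_i\le a$ and $v$ is counted in Lemma~\ref{lem:degree}(a). If the test also calls $\Sparse_i(w)$, then $vw$ was violated and $v$ stayed undecided. By Lemma~\ref{lem:degree}, the number of neighbors $v$ whose test would call
\begin{equation}\label{eq:calls}
\Hist_i(w)\ \text{ is }\ \tO(q^{\ell+j-i}),\qquad\quad
\Sparse_i(w)\ \text{ is }\ \tO(q^{\ell+j-i-1}\omega_i(w)).
\end{equation}
The first bound also holds for $i=j$, by part (c). These sets of neighbors are fixed by our conditioning.

\emph{The sparse step.} Call $\Sparse_j(u)$ for every $u$, and count its work with weight $\omega_j(u)$. Given the sets $S_{j,\ell}$, apply Lemma~\ref{lem:probe} with $\varphi(s)=\min(q,\beta/s)$. Each ordered pair is probed with expected total weight at most $\beta(1+\ln q)=O(1)$. An edge lies in $S_{j,\ell}$ with probability $q^{1-\ell}$. By \eqref{eq:calls}, the tests therefore call $\Hist_i(w)$ with expected weight $\tO(q^{j-i+1})$, and $\Sparse_i(w)$ with expected weight $\tO(q^{j-i}\omega_i(w))$.

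The procedure $\Sparse_j(v)$ itself is entered with expected weight at most $q+O(\E\deg_{\Gamma_j}(v))$. This is $\tO(q)$ by Lemma~\ref{lem:degree}(c). Each entry calls $\Hist_j(v)$ and pays \eqref{eq:raw}. Removing the conditioning, we obtain
\begin{equation}\label{eq:rec}
B_j\le\tO\Bigl(Wq^j+\sum_{i\le j}q^{j-i+1}A_i+\sum_{i<j}q^{j-i}B_i\Bigr).
\end{equation}

\emph{The matching step.} By Lemmas~\ref{lem:degree}(c) and~\ref{lem:match}, evaluating it at all vertices reads each list of $R_j$ an expected $\tO(1)$ times. Scanning all slots costs $n\Delta=Wq^k\le Wq^j$, because this step is only run for $j>k+1$. The tests obey \eqref{eq:calls} with $\ell=0$. So the right side of \eqref{eq:rec} bounds this cost too, and hence it bounds $A_{j+1}$. Since $A_1=O(n)$, induction gives the bounds on $A_j$ and $B_j$.

\emph{The dense step.} A vertex rings in time with probability at most $q^{-L_j}$, independently of earlier rounds. The cost is thus $\tO(n+q^{-L_j}(A_j+Wq^k))=\tO(W)$.
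\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:slot}
Let $(\delta,C)$ be achievable and let $\eps>0$ be fixed. With slot access, a $(1/C-\eps,\,O(\Delta/\log n))$-approximation of $\mu$ can be computed, with high probability, in $\tO(n\Delta^{1-\delta})$ time.
\end{theorem}
\begin{proof}
Write $Z=\sum_vZ(v)$ by splitting the contribution of each edge of $M_j$ equally between its endpoints. Then $Z(v)\in[0,2H]$, and $\Hist_{N+1}(v)$ determines it.

One \emph{trial} executes the dense steps, samples $r=\lceil n/(\beta^2\Delta)\rceil$ independent uniform vertices $v_i$, and computes $\widehat Z=\frac nr\sum_iZ(v_i)$. Given the randomness of Algorithm~\ref{alg:main}, this has mean $Z$ and variance at most $2H\beta^2\Delta Z$. Since $\E Z=O(\Delta)$, we get $\E|\widehat Z-Z|=O(\beta\Delta)$.

By Lemma~\ref{lem:time}, the expected cost on $\mathcal G_N$ is $\tO(W)+\frac rnA_{N+1}=\tO(W)$. By Markov's inequality, a time limit of $\tO(W)$ is exceeded with probability $O(\beta)$. The trial returns $0$ in that case, and $\min(\widehat Z,\Delta)$ otherwise. By Lemmas~\ref{lem:upper} and~\ref{lem:lowerZ}, and since $\mu\le\Delta$, its expectation lies between $(1-O(\eps))\mu-O(\beta\Delta)$ and $(C+O(\eps))\mu$.

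By Hoeffding's inequality, the average of $O(\log^3n)$ independent trials is within $\beta\Delta$ of this expectation with high probability. Subtract $\beta\Delta$, divide by $C+O(\eps)$, and rescale $\eps$.
\end{proof}

\section{Three Selling Rules}\label{sec:rules}

If $\delta\ge1/2$, every admissible set has at most $k$ elements. Indeed, when $i>k$ it has at most $N-i\le k$ elements. The first two rules use only this property.

\subsection{The Ratio $2/3$}

\begin{lemma}\label{lem:rule23}
For every rational $\rho\in(0,1/2]$, the pair $(1-\rho,\frac3{4\rho})$ is achievable.
\end{lemma}
\begin{proof}
Let $4$ divide $N$. Call the rounds $j\le N/4$ \emph{early} and the others \emph{late}. Put $P_j=\clip(3y_j-1)$ in early rounds and $P_j=y_j$ in late rounds. Let $z$ be the mean of the $N/2$ largest values $P_j$. We first construct rates that satisfy (R1) with $C=3/2$, and rescale at the end.

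Write $\avg\cdot$ for the average over early rounds. For every $\lambda$,
\begin{equation}\label{eq:top}
z\le\lambda+\tfrac12\avg{(P-\lambda)^+}+\frac2N\sum_{j\text{ late}}(y_j-\lambda)^+ .
\end{equation}
By continuity and monotonicity there is a unique $\theta\in[0,1]$ with
\begin{equation}\label{eq:theta0}
\theta^2+\avg{(\theta^2-P)^+}=\avg{P^2}.
\end{equation}
It depends only on the early rounds. Put $\lambda_0=\theta^2$ and $\lambda_1=1-(1-\theta)^2\ge\lambda_0$. We claim that
\begin{equation}\label{eq:theta1}
(1-\theta)^2+\avg{(P-\lambda_1)^+}\le\avg{(1-P)^2}.
\end{equation}
For $P\in[0,1]$, the AM--GM inequality gives
\[
(P-\theta)^2-(1-\theta)(\lambda_0-P)=P^2+P+\theta^3-3P\theta\ge0 .
\]
Replacing $(P,\theta)$ by $(1-P,1-\theta)$ gives $(P-\theta)^2\ge\theta(P-\lambda_1)$. At most one of $\lambda_0-P$ and $P-\lambda_1$ is positive. Hence
\begin{align*}
(1-\theta)\bigl[\theta^2+(\lambda_0-P)^+\bigr]+\theta\bigl[(1-\theta)^2+(P-\lambda_1)^+\bigr]
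&\le\theta(1-\theta)+(P-\theta)^2\\
&=(1-\theta)P^2+\theta(1-P)^2 .
\end{align*}
Averaging and using \eqref{eq:theta0} proves \eqref{eq:theta1} when $\theta>0$. If $\theta=0$, all early $P_j$ vanish and \eqref{eq:theta1} is immediate.

Define the rates by
\[
h_j=6P_j\quad(j\text{ early}),\qquad\qquad h_j=2(y_j-\lambda_0)^+/y_j\quad(j\text{ late}),
\]
with $0/0=0$. In early rounds, $h_jy_j\ge2(P_j+P_j^2)$. As (R1) is linear in $x$, we check only $x=0$ and $x=1$.

\emph{The case $x=0$.} Use $(P-\lambda_0)^+=P-\lambda_0+(\lambda_0-P)^+$ in \eqref{eq:top}. With \eqref{eq:theta0}, this gives
\[
z\le\tfrac12\avg{P+P^2}+\frac2N\sum_{j\text{ late}}(y_j-\lambda_0)^+\le\frac1N\sum_jh_jy_j .
\]

\emph{The case $x=1$.} Every $y\in[0,1]$ satisfies
\[
(y-\lambda_1)^++(y-\lambda_0)^+(1-y)/y\le(1-\theta)^2 .
\]
For $y\ge\lambda_1$ the left side is at most $1-\lambda_1$. For $\lambda_0<y<\lambda_1$ it equals $1+\theta^2-y-\theta^2/y$, and $y+\theta^2/y\ge2\theta$. For smaller $y$ it is zero. There are $3N/4$ late rounds, so \eqref{eq:top} and \eqref{eq:theta1} give
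\begin{align*}
z+\frac1N\sum_{j\text{ late}}h_j(1-y_j)
&\le\lambda_1+\tfrac12\avg{(P-\lambda_1)^+}+\tfrac32(1-\theta)^2
\le1+\tfrac12\avg{(1-P)^2}.
\end{align*}
The early rounds satisfy $\frac1N\sum h_j(1-y_j)\le\frac12\avg{2P-P^2}$. The two bounds add up to $3/2$, as required.

Now divide $z$ and all rates by $2\rho$, so that (R1) holds with $C=3/(4\rho)$. Set $H=3/\rho$, and $\kappa_j=1/\rho$ for $j>k$. To check (R2), choose $\rho N$ rounds outside $X$. The rescaled $z$ is at least the mean of $P_j$ over these rounds. Moreover, $P_j+P'_j\ge1-3d_j$ in early rounds and $P_j+P'_j\ge1-d_j$ in late rounds. All rounds after $t$ are late, so (R2) follows.
\end{proof}

\subsection{Ratios Close to $1/2$}

\begin{lemma}\label{lem:rulehalf}
For every rational $\rho\in(0,1/2]$, the pair $(1-\rho,\,2-\rho/2048)$ is achievable.
\end{lemma}
\begin{proof}
Put $T=2/\rho\ge4$ and $s=1/(128\sqrt T)$. Let $r=N/T\ge4$ be an integer and let $J=N-r$. Define
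\[
s_j=s(1+j/N),\qquad F_j=\clip\bigl(\tfrac12+(y_j-\tfrac12)/s_j\bigr).
\]
Keep $r$ registers, initially $0$. In round $j\le J$, raise a smallest register to $F_j$ if $F_j$ exceeds it. Let $a_j\ge0$ be the increase, let $c_j$ be the mean of the registers afterwards, and let $c=c_J$. Let $\bar y$ be the mean of the last $r$ prices. The rule is
\[
z=c+(1-c)\bar y,\qquad h_j=Ta_j/y_j\ \ (j\le J),\qquad h_j=T(1-c)\ \ (j>J),
\]
again with $0/0=0$. Set $H=T/s$, $\kappa_j=T$ for $j>J$, and $\kappa_j=0$ otherwise. If $a_j>0$ then $y_j\ge1/4$, so $h_j\le H$.

If $t\le J$, then (R2) follows from $z\ge\bar y$. Otherwise choose $r$ rounds in $[J]\setminus X$, which is possible as $J-k=r$. The registers hold the $r$ largest values $F_j$, so $z\ge c$ is at least the mean of $F_j$ over these rounds. Now (R2) follows from $F_j+F'_j\ge1-d_j/s$.

Since $z=\frac1N\sum h_jy_j$, condition (R1) asks that $\frac1N\sum h_j\le2-1/(1024T)$. If $a_j>0$, then $y_j\ge(1+u)/2$, where $u=2s_j(F_j-\frac12)$ and $|u|\le2s$. Hence
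\[
1/y_j\le2-4s_j(F_j-\tfrac12)+16s^2 .
\]
Let $V_j$ be the mean of $P(1-P)$ over the register values $P$ after round $j$. Then
$r(V_j-V_{j-1})=a_j^2-2a_j(F_j-\frac12)$. Summation by parts and $V_J\le1-c$ give
\[
\sum_{j\le J}s_j(V_j-V_{j-1})\le2s(1-c)-\frac sN\sum_{j\le J}V_j .
\]
Put $\Xi=\frac1r\sum_{j\le J}(V_j/T+a_j^2)$. Combining the last three formulas,
\[
\frac1N\sum_jh_j\le2c+16s^2+(1+4s)(1-c)-2s\Xi\le2+16s^2-\frac{1-c}2-2s\Xi .
\]
This suffices if $c<3/4$. It also suffices if $\Xi\ge1/(8\sqrt T)$, by the choice of $s$. We prove this bound on $\Xi$ when $c\ge3/4$.

We may assume $\frac1r\sum a_j^2\le1/16$, as otherwise the bound is immediate. The minimum register never decreases, so each register exceeds it by at most that register's last increase. Hence the variance $c_j(1-c_j)-V_j$ of the registers is at most $1/16$. In each round with $c_j\in[1/4,3/4]$ we thus have $V_j\ge1/8$, and so $V_j/T+a_j^2\ge a_j/\sqrt{2T}$. Over these rounds, $\sum a_j/r\ge1/2-1/r\ge1/4$. Therefore $\Xi\ge1/(4\sqrt{2T})\ge1/(8\sqrt T)$.
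\end{proof}

\subsection{Ratios Close to $1$}

\begin{lemma}\label{lem:ruleone}
For every integer $m\ge2$, the pair $(2^{1-m},\frac m{m-1})$ is achievable.
\end{lemma}
\begin{proof}
Split $[N]$ into the $m$ blocks $(0,k],(k,2k],(2k,4k],\dots,(N/2,N]$. Give round $j$ weight $\gamma_j$, the reciprocal of the length of its block. The weights are nonincreasing and sum to $m$.

An admissible set has weight at most $1$. This is clear if $i\le k$. If $i$ lies in a block $(b,2b]$, the weight is at most $(2b-i)/b+(2i-2b)/(2b)=1$.

Set $h_j=N\gamma_j/(m-1)$, $z=\frac1N\sum h_jy_j$, $H=2^m$, and $\kappa_j=h_j$ for $j>k$. Then (R1) holds with equality. Also $\frac1N\sum_{j\notin X}h_j\ge1$, so (R2) follows from $y_j+y'_j+d_j\ge1$.
\end{proof}

\section{Multiplicative Approximation}\label{sec:mult}

\begin{proof}[Proof of Theorem~\ref{thm:list}, and of Theorem~\ref{thm:range} for adjacency lists]
Find all degrees by binary search, and answer $0$ if there are no edges. Otherwise Proposition~\ref{prop:beh} gives an integer $\Delta$ with $2\mu\le\Delta\le6\mu$. Let $B$ be the set of vertices of degree greater than $\Delta$.

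A vertex of degree greater than $2\mu$ belongs to every maximum matching. Deleting it lowers the matching number by one, and every other degree by at most one. Repeating this argument shows that $\mu(G)=|B|+\mu(G-B)$.

The lists of $G$ give slot access to $G-B$, if we treat the vertices of $B$ as isolated. Apply Theorem~\ref{thm:slot} to this graph and add $|B|$. The additive error is $o(\mu)$, so it can be absorbed in the ratio. Every achievable pair $(\delta,C)$ thus gives every fixed multiplicative ratio below $1/C$, in $\tO(n\mu^{1-\delta})$ time.

For Theorem~\ref{thm:list}, use Lemma~\ref{lem:rule23} with $\rho=1/2-\gamma$, for a rational $\gamma\in(\eps/2,3\eps/4)$. Then $1/C=2/3-4\gamma/3>2/3-\eps$, and the time is $\tO(n^{1.5-\gamma})=O(n^{1.5-\eps/2})$. For Theorem~\ref{thm:range}, use Lemmas~\ref{lem:rulehalf} and~\ref{lem:ruleone}, noting that $1/(2-\rho/2048)\ge1/2+\rho/8192$.
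\end{proof}

\section{Algorithm with Access to the Adjacency Matrix}\label{sec:matrix}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}, and of Theorem~\ref{thm:range} for adjacency matrices]
The matrix gives slot access with $\Delta=n$: slot $w$ of $v$ holds $w$ if $vw\in E$, and is empty otherwise. Apply Theorem~\ref{thm:slot} with the same rules as in Section~\ref{sec:mult}. The additive error is $O(n/\log n)$.
\end{proof}

\section{Lower Bound for Beating $1/2$}\label{sec:lower}

Fix a large integer $b$, and put $m=4b-1$, $T=6b^3$ and $D=n^{1/(4T)}$. We first treat matrix queries.

\subsection{The Two Distributions}

A \emph{label} is a pair $(\tau,\xi)\in[T]\times\{\pm1\}^T$. It defines a walk on $\{0,\dots,m\}$. We set $X_s=b$ for $s\le\tau$. After that $X_s=X_{s-1}+\xi_s$, until the walk is absorbed at $0$ or $m$. For a uniform label, $\E X_T=b$. The \emph{$s$-prefix} of the label is $(\tau,\xi_1,\dots,\xi_s)$. Two labels are \emph{$s$-compatible} if $\tau,\tau'\le s$ and $X_s+X'_s=m$. This depends only on their $s$-prefixes.

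\begin{lemma}\label{lem:pair}
There is a random pair of labels whose two marginals average to the uniform distribution, and which is $s$-compatible for some $s$ with probability at least $1-1/b$.
\end{lemma}
\begin{proof}
Consider an infinite uniform sign sequence, driving a walk from $b$ that is absorbed at $0$ and $m$. The walk reaches $a\in\{b,\dots,m\}$ with probability $b/a$. Its expected absorption time is $b(m-b)\le3b^2$. Call it \emph{high} if it reaches $2b$, and \emph{low} otherwise. Each type has probability $1/2$.

Let $Y$ be the maximum of the walk. For $b\le a<2b$,
\[
\Pr[Y\le a]=1-\frac b{a+1}\le\frac b{m-a}=\Pr[Y\ge m-a],
\]
because $\frac1{a+1}+\frac1{m-a}\ge\frac4{m+1}=\frac1b$. So we can couple a low walk and a high walk such that their maxima satisfy $Y+Y'\ge m$. Let $h$ be the first time the low walk is at $Y$, and $h'$ the first time the high walk is at $m-Y$. Then $\E[h+h']\le6b^2$.

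Choose $s\in[T]$ uniformly, and take start times $\tau\equiv s-h$ and $\tau'\equiv s-h'\pmod T$. Each start time is uniform and independent of its walk. Form each label by placing its sign sequence after its start time, with fresh signs before it. The marginals then average to the uniform distribution. The labels are $s$-compatible unless $s\le\max(h,h')$, which has probability at most $6b^2/T=1/b$.
\end{proof}

We define distributions YES and NO on $n$-vertex graphs. All random choices below are independent.
\begin{enumerate}
\item Each vertex $v$ gets a uniform label and \emph{flags} $J_1(v),\dots,J_T(v)$. Each flag is set with probability $1/(bT)$.
\item Each vertex pair is a \emph{host pair} of at most one layer. It has layer $s\in[T]$ with probability $D^{T+1-s}/n$.
\item In YES, a host pair of layer $s$ is \emph{free} with probability $\pi_s=D^{s-T-3/4}$. In NO, no pair is free.
\item A host pair $uv$ of layer $s$ is \emph{rigid} if it is not free and neither $J_s(u)$ nor $J_s(v)$ is set. Its \emph{signature} $(\sigma_i)_{s<i\le T}$ is given by $\sigma_i=\xi_i(u)\xi_i(v)$ if it is rigid, and consists of fresh uniform signs otherwise.
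\item A host pair of layer $s$ is an edge if its labels are $s$-compatible and all signs in its signature are $-1$. There are no other edges.
\end{enumerate}

\begin{lemma}\label{lem:gap}
With probability $1-o(1)$, we have $\mu\ge(1/2-1/b)n$ in YES and $\mu\le(1/4+2/b)n$ in NO.
\end{lemma}
\begin{proof}
In NO, the two walks of a rigid edge of layer $s$ are mirror images from time $s$ on. Hence $X_T(u)+X_T(v)=m$. Every other edge has an endpoint with a set flag. So $X_T(v)/m+\mathbf1[v\text{ has a set flag}]$ is a fractional vertex cover. By concentration, its size is at most $(b/m+1/b+o(1))n$.

In YES, let $p(a,a')$ be the distribution from Lemma~\ref{lem:pair}. The label counts are concentrated. We can therefore reserve, for every $(a,a')$, two sets of $(1-o(1))p(a,a')n/2$ vertices with labels $a$ and $a'$, of equal size and with all sets disjoint. Suppose $a,a'$ are $s$-compatible. Each pair between the two sets is independently a free edge of layer $s$, with probability at least $2^{-T}D^{1/4}/n$. This is far above the threshold $\Theta(\log n/n)$ for a perfect matching in a random bipartite graph. Thus $\mu\ge(1-1/b-o(1))n/2$.
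\end{proof}

\subsection{Indistinguishability}

\begin{lemma}\label{lem:indist}
An algorithm making $nD^{1/2}$ matrix queries distinguishes YES from NO with advantage $o(1)$.
\end{lemma}
\begin{proof}
We may assume that the algorithm is deterministic and never repeats a query. We strengthen the oracle. It tells whether the queried pair is a host pair. If so, it reveals the layer $s$, both $s$-prefixes and the signature. These determine whether the pair is an edge.

\emph{The host pairs found form a forest.} The host status of an unqueried pair is independent of all answers so far. So the expected number of layer-$s$ pairs found is at most $D^{T+3/2-s}$. Stop the experiment if more than $D^{T+1}$ host pairs are found. Also stop if a new host pair has both endpoints in previously found host pairs. The first event has probability $O(D^{-1/2})$. Until it happens, only $O(D^{2T+2})$ queries can cause the second event, each with probability $O(D^T/n)$. So in either distribution we stop with probability $o(1)$.

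Until we stop, each new host pair attaches a new vertex $w$ as a child of a vertex $v$. If both are new, we make $v$ a root. The label and flags of $w$ are independent of the past. Hence, if the layer is $s$, we can generate the same distribution as follows. Draw the $s$-prefix of $w$ and the signature uniformly, independently of the flags and of whether the pair is free. For $i>s$, define $\xi_i(w)=\sigma_i\xi_i(v)$ if the pair is rigid, and let $\xi_i(w)$ be a fresh sign otherwise.

\emph{Few pairs need to be inspected.} Evaluate these definitions only when needed. To report $\xi_i(v)$, \emph{trace} it up the forest. At a root, or at a vertex whose parent pair has layer at least $i$, the sign was drawn directly and the trace ends. At a parent pair of layer $s<i$, \emph{inspect} the pair: look at whether it is free, and at the flags $J_s$ of both endpoints. Continue to the parent if the pair is rigid, and end otherwise. A new host pair of layer $s'$ starts at most $T$ traces, all with $i\le s'$.

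Consider the NO experiment, and let $I_s$ be the number of distinct layer-$s$ pairs inspected. They have distinct children, so at least $I_s$ distinct flags $J_s$ are looked at. When first looked at, such a flag is set with probability $1/(bT)$, independently of the past. A trace sees at most two set flags before it ends. Only traces started by layers above $s$ look at flags $J_s$. Therefore
\[
\E I_s\le bT\cdot2T\sum_{s'>s}D^{T+3/2-s'}=O(D^{T+1/2-s}).
\]

Finally, run both experiments with the same randomness, with NO ignoring the choice of free pairs. Their answers agree unless NO inspects a pair that is free in YES. This has probability at most $\sum_s\pi_s\E I_s=O(D^{-1/4})=o(1)$.
\end{proof}

\subsection{Allowing Adjacency List Queries}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We pad the lists with dummy vertices, an idea from \cite{PR07}. Assume $b$ divides $n$. Split $V$ into blocks $V_1,\dots,V_{n/b}$ of size $b$. Call an edge \emph{good} if it joins two different blocks and is the only edge between them. The expected number of other edges is $O(D^{2T})=O(\sqrt n)$.

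To build $G'$, start with the complete bipartite graph between $V$ and new vertices $x_1,\dots,x_{n/b}$, with all lists in a fixed order. For each good edge $uv$, with $u\in V_i$ and $v\in V_j$, replace $vx_i$ and $ux_j$ by $uv$ and $x_ix_j$. The new edges take the list positions of the old ones.

The graph $G'$ is simple, and its degrees do not depend on $G$. Each list entry and each matrix entry of $G'$ is determined by the edges of $G$ between one pair of blocks. So a query to $G'$ can be answered with $b^2$ matrix queries to $G$. Moreover, $\mu(G)-o(n)\le\mu(G')\le\mu(G)+n/b$ with probability $1-o(1)$.

Take $b=\lceil20/\eps\rceil$. By Lemma~\ref{lem:gap}, a $(1/2+\eps,o(n))$-approximation of $\mu(G')$ is at most $(1/4+3/b)n$ in NO. In YES it is at least $(1/4+\eps/2-1/b-o(1))n$, which is larger. By Lemma~\ref{lem:indist}, computing it takes at least $nD^{1/2}/b^2=n^{1+1/(48b^3)}/b^2$ queries. Since $G'$ has at most $2n$ vertices, the theorem follows.
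\end{proof}

\end{document}
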